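# The Levine–Weinberger conjecture in the plane and in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda_k$ and $\mu_k$ be the Dirichlet and Neumann eigenvalues of a bounded open set in $\mathbb R^d$, $d\ge2$. We prove that $\mu_{k+2}\le\lambda_k$ for all $k$. This settles the planar case of the conjecture $\mu_{k+d}\le\lambda_k$. We also prove the conjecture for all $d\ge20$, and in the remaining dimensions for all $k$ beyond a threshold independent of the domain. Finally, we prove Filonov's conjecture that the index shift is exponentially large in $d$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a nonempty bounded open set. Let $0<\lambda_1\le\lambda_2\le\cdots$ and $0=\mu_1\le\mu_2\le\cdots$ be the min–max values of $\|\nabla u\|^2/\|u\|^2$ on $H^1_0(\Omega)$ and $H^1(\Omega)$. For Lipschitz $\Omega$ these are the Dirichlet and Neumann eigenvalues. We assume neither regularity nor connectedness.

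For convex domains, Payne [19] (for $d=2$) and Levine and Weinberger [16] proved
$$\mu_{k+d}\le\lambda_k\qquad\text{for all }k\ge1.\tag{LW}$$
Lotoreichik and Rohleder [18] gave a direct proof for convex polyhedra, together with analogues for mixed boundary conditions. It is a long-standing conjecture that (LW) holds without convexity; see [3, 17, 23]. We call this the Levine–Weinberger conjecture.

### Previous results

The best results for non-convex domains are the following.

- Friedlander [13] and Filonov [6] proved $\mu_{k+1}<\lambda_k$. This has remained the best inequality valid for all Lipschitz domains and all $k$.
- Rohleder proved $\mu_{k+2}\le\lambda_k$ for simply connected planar Lipschitz domains [20], and later strict inequality [21].
- For $k=1$, the inequality $\mu_3<\lambda_1$ is due to Tang and Zhang [23] for $d=2$ and to Filonov [8] for $d\ge3$.
- Filonov [7] obtained an index shift $c(e/2)^d$ for $k=1$, and for all $k$ when $\Omega$ is convex or lies in a sufficiently thin slab. He conjectured an exponential shift for all $\Omega$ and $k$ [7, Conjecture 1.5].
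- For Lipschitz domains with $d\ge4$, a shift $c_\Omega k^{1-3/d}$ holds with a domain-dependent constant [9, 12]. Freitas and Gama [12] conjectured a shift $c_dk^{1-1/d}$, and proved it for $k\ge k^*(\Omega)$ under a condition on billiard trajectories.

### New results

The following theorems hold for every nonempty bounded open $\Omega\subset\mathbb R^d$ and every $k\ge1$.

**Theorem A.** *If $d\ge2$, then $\mu_{k+2}\le\lambda_k$.*

In the plane the shift 2 is optimal, since $\mu_4>\lambda_1$ for a disc.

**Theorem B.** *If $d\ge20$, then $\mu_{k+d}<\lambda_k$. Moreover, there is an absolute constant $c>0$ such that $\mu_{k+\lceil c(e/2)^d\rceil}\le\lambda_k$ for all $d\ge2$.*

**Theorem C.** *Let $0<\theta<1-3/d$ if $d\ge4$, and $0<\theta<1/9$ if $d=3$. There is $c=c(d,\theta)>0$, independent of $\Omega$, such that $\mu_{k+\lceil ck^\theta\rceil}<\lambda_k$.*

**Corollary.** *There is an absolute constant $k_0$ such that $\mu_{k+d}\le\lambda_k$ holds for every $\Omega$ whenever $d=2$, or $d\ge20$, or $k\ge k_0$.*

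Thus the conjecture holds for all but finitely many pairs $(d,k)$. We do not settle the cases $3\le d\le19$, $k<k_0$, where Theorem A gives the shift 2. Nor do we prove strictness in Theorem A or reach the exponent $1-1/d$.

### Methods

As in [16, 18], the proof of Theorem A uses derivatives of Dirichlet eigenfunctions. We use them only as $L^2$ functions, so no boundary terms arise. If $\mu_{k+2}>\lambda_k$, they give a family of invertible matrices over a ball whose boundary values are topologically nontrivial, which is impossible. The formula defining $\Phi_\zeta$ below is modelled on the realization formulas associated with Gleason's problem in the unit ball. Rohleder [20] earlier used vector fields in place of scalar trial functions.

Theorems B and C use superpositions of the plane waves of [6, 13]. The operator $L$ below, and the idea of counting its eigenvalues by trace estimates, come from Filonov and Safarov [9, 22]. We also use Kröger's averaging argument [15], which Filonov [7] combined with the Faber–Krahn inequality.

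### Notation

Fix $k$ and rescale so that $\lambda_k=1$. Let $E$ be the complex span of the first $k$ Dirichlet eigenfunctions, and let $A$ be the Neumann Laplacian. Put $D=-i\nabla$ and
$$Q(u)=\int_\Omega\big(|\nabla u|^2-|u|^2\big).$$
The dot product on $\mathbb C^d$ is bilinear. For $f\in L^2(\Omega)$, the function $\hat f(\xi)=\int_\Omega f(x)e^{-i\xi\cdot x}dx$ is entire. For $\psi\in E$ we have $\widehat{D\psi}=\xi\hat\psi$ and $Q(\psi)\le0$, that is,
$$\int_{\mathbb R^d}(1-|\xi|^2)|\hat\psi(\xi)|^2\,d\xi\ge0.\tag{1}$$

## 2. Proof of Theorem A

Suppose that $\mu_{k+2}>1$. Let $\mathcal N$ be the spectral subspace of $A$ for $[0,1]$, and let $P$ be the orthogonal projection onto it. Then $\dim\mathcal N\le k+1$, and $A\ge\mu$ on $\mathcal N^\perp$ for some $\mu>1$.

### 2.1. A family of maps into $\mathcal N$

Define $R:L^2(\Omega)\to L^2(\Omega;\mathbb C^d)$ by
$$Rg=DA^{-1}(I-P)g.$$
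Since $\|Rg\|^2=\langle A^{-1}(I-P)g,(I-P)g\rangle$, we have $\|R\|\le\mu^{-1/2}<1$. Testing the equation $Au=(I-P)g$ against $e^{-i\xi\cdot x}\in H^1(\Omega)$ gives
$$\hat g(\xi)=\widehat{Pg}(\xi)+\xi\cdot\widehat{Rg}(\xi),\qquad\xi\in\mathbb C^d.\tag{2}$$

For $\zeta$ in the closed unit ball $\mathbb B\subset\mathbb C^d$, put
$$\Phi_\zeta=P(I-\zeta\cdot R)^{-1}:L^2(\Omega)\to\mathcal N,\qquad \mathcal N_\zeta=\{v\in\mathcal N:\hat v(\zeta)=0\}.$$
The operator $\Phi_\zeta$ is norm continuous in $\zeta$. For real $\xi$, put
$$\begin{aligned}p_\zeta(\xi)&=|1-\zeta\cdot\xi|^2-(1-|\zeta|^2)(1-|\xi|^2)\\&=(1-|\zeta|^2)|\xi-\zeta|^2+|\bar\zeta\cdot(\xi-\zeta)|^2.\end{aligned}\tag{3}$$
The first expression shows that $p_{\bar\zeta}=p_\zeta$. The second shows that $p_\zeta>0$ almost everywhere.

**Lemma 1.** *Let $\zeta\in\mathbb B$ and $f\in L^2(\Omega)$.*

*(i) We have $\widehat{\Phi_\zeta f}(\zeta)=\hat f(\zeta)$. The spaces $\mathcal N_\zeta$ form a continuous vector bundle over $\mathbb B$ of rank $\dim\mathcal N-1$.*

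*(ii) If $f\ne0$ and $\Phi_\zeta f=0$, then*
$$\int_{\mathbb R^d}(1-|\xi|^2)\frac{|\hat f(\xi)|^2}{p_\zeta(\xi)}\,d\xi<0,$$
*provided the integral converges absolutely.*

*Proof.* Let $g=(I-\zeta\cdot R)^{-1}f$ and $F=Rg$. Then $f=g-\zeta\cdot F$, so (2) gives
$$\hat f(\xi)=\widehat{\Phi_\zeta f}(\xi)+(\xi-\zeta)\cdot\hat F(\xi).$$
Setting $\xi=\zeta$ proves the identity in (i). Some $f$ has $\hat f(\zeta)\ne0$, so the functional $v\mapsto\hat v(\zeta)$ is nonzero on $\mathcal N$. It is continuous in $\zeta$, and (i) follows.

In (ii) we have $\hat g=\xi\cdot\hat F$, $\hat f=(\xi-\zeta)\cdot\hat F$ and $\|F\|<\|g\|$. We claim that the first two relations imply, at each real $\xi$,
$$(1-|\xi|^2)|\hat f|^2\le p_\zeta(\xi)\big(|\hat F|^2-|\hat g|^2\big).\tag{4}$$
This is an algebraic inequality in $\xi,\zeta,\hat F$, so by continuity we may assume $|\zeta|<1$.

Give $\mathbb C^d\times\mathbb C$ the Hermitian form $|z'|^2-|z_0|^2$. The Gram matrix of $(\xi,1)$, $(\bar\zeta,1)$ and $(\hat F,\hat g)$ is
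$$\begin{pmatrix}|\xi|^2-1&\zeta\cdot\xi-1&0\\ \bar\zeta\cdot\xi-1&|\zeta|^2-1&-\overline{\hat f}\\0&-\hat f&|\hat F|^2-|\hat g|^2\end{pmatrix}.$$
The form has signature $(d,1)$ and the middle entry is negative. Hence the matrix has exactly one negative eigenvalue, and its determinant is nonpositive. This is (4).

Now divide (4) by $p_\zeta$, integrate, and use Plancherel's theorem. ∎

**Lemma 2.** *Let $\zeta\in\mathbb B$. Let $\ell(\xi)$ be an $n\times n$ matrix of complex polynomials of degree at most one, with $\ell(\xi)^*\ell(\xi)=p_\zeta(\xi)I$ for real $\xi$. Suppose that for each $\alpha$, the $\alpha$-th row of $\ell$ vanishes at a point $\zeta_\alpha\in\{\zeta,\bar\zeta\}$. Then*
$$T:E^n\to\bigoplus_{\alpha=1}^n\mathcal N_{\zeta_\alpha},\qquad(T\psi)_\alpha=\Phi_{\zeta_\alpha}\big(\ell(D)\psi\big)_\alpha,$$
*is an isomorphism.*

*Proof.* Put $f=\ell(D)\psi\in L^2(\Omega)^n$. Then $\hat f=\ell\hat\psi$, so $\hat f_\alpha(\zeta_\alpha)=0$. By Lemma 1(i), $T$ maps into the stated space.

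On $\mathbb R^d$ we have $\sum_\alpha|\hat f_\alpha|^2=p_\zeta|\hat\psi|^2$. Suppose $T\psi=0$ and $\psi\ne0$, so that $f\ne0$. Apply Lemma 1(ii) to each nonzero $f_\alpha$; the integrals converge because $\psi\in H^1_0(\Omega)^n$. Summing gives $\int(1-|\xi|^2)|\hat\psi|^2<0$, contrary to (1).

Thus $T$ is injective. Its domain has dimension $nk$ and its target has dimension at most $nk$. ∎

### 2.2. The plane

For a real vector $a$ with $|a|\le1$, let
$$B_a=\big((1-|a|^2)I+aa^{\mathsf T}\big)^{1/2}.$$
This matrix is continuous in $a$, and equals $aa^{\mathsf T}$ when $|a|=1$.

Let $d=2$. Put $X(\xi)=B_a(\xi-a)$ and $\ell_a^\pm=X_1\pm iX_2$. Then $\ell_a^\pm(a)=0$, and $|\ell_a^\pm|^2=p_a$ by (3). By Lemma 2, both maps
$$T_a^\pm=\Phi_a\ell_a^\pm(D):E\to\mathcal N_a$$
are isomorphisms. Hence $\det\big((T_a^-)^{-1}T_a^+\big)$ is continuous and nowhere zero on the closed unit disc.

For $a=(\cos\vartheta,\sin\vartheta)$ we have $\ell^\pm_a(\xi)=e^{\pm i\vartheta}(a\cdot\xi-1)$. The determinant therefore equals $e^{2ik\vartheta}$ on the boundary. Its winding number is $2k\ne0$, a contradiction. This proves Theorem A for $d=2$.

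### 2.3. Arbitrary dimension

Define real-linear maps $\gamma_r$ from $\mathbb C^r$ to the complex matrices of size $2^{r-1}$ by
$$\gamma_1(y)=y,\qquad\gamma_r(y_1,y')=\begin{pmatrix}y_1I&\gamma_{r-1}(y')\\-\gamma_{r-1}(y')^*&\bar y_1I\end{pmatrix}.$$
By induction, $\gamma_r(y)^*\gamma_r(y)=|y|^2I$. We use Bott periodicity in the following form [2].

> The restriction of $\gamma_r$ to $S^{2r-1}$ generates the stable homotopy group $\pi_{2r-1}(GL(\mathbb C))\cong\mathbb Z$, in which addition is induced by direct sum.

In particular, the direct sum of $k\ge1$ copies of this map is not null-homotopic.

**A family on the complex sphere.** For $|\zeta|=1$, let $t_\zeta(\xi)=\bar\zeta\cdot\xi-1$. Then $t_\zeta(\zeta)=0$ and $|t_\zeta|^2=p_\zeta$. By Lemma 2,
$$S(\zeta)=\Phi_\zeta t_\zeta(D):E\to\mathcal N_\zeta$$
is an isomorphism. The bundle $(\mathcal N_\zeta)$ therefore has rank $k$. It is trivial because $\mathbb B$ is contractible. Fix a continuous identification $\mathcal N_\zeta\cong E$ over $\mathbb B$. Then $S$ is a continuous map $S^{2d-1}\to GL(E)$.

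**A family on a ball.** Let $r=\lceil d/2\rceil$, $n=2^{r-1}$ and $\gamma=\gamma_r$.

- For even $d$, put $\mathbb K=\mathbb R$ and identify $\mathbb R^d$ with $\mathbb C^r$.
- For odd $d$, put $\mathbb K=\mathbb C$ and identify $\mathbb R^{d-1}$ with $\mathbb C^{r-1}$.

In both cases $\mathbb K\times\mathbb R^{d-1}=\mathbb C^r$. Consider the convex body
$$Z=\{(w,a)\in\mathbb K\times\mathbb R^{d-1}:|w|\le1,\ |a|\le1\}.$$
For $(w,a)\in Z$, put $c=\sqrt{1-|a|^2}$ and $\zeta=(cw,a)\in\mathbb C^d$. Then $1-|\zeta|^2=c^2(1-|w|^2)$, so $\zeta\in\mathbb B$, and $|\zeta|=1$ on $\partial Z$.

For $\xi\in\mathbb R^d$, write $\xi-\zeta=(\eta_1,\eta')$ and $u=a\cdot\eta'$. Both $\eta'$ and $u$ are real. Define
$$X(\xi)=\Big(c\eta_1+wu,\ \sqrt{1-|w|^2}\,B_a\eta'\Big)\in\mathbb K\times\mathbb R^{d-1}.$$
Expanding, and using the second expression in (3), gives
$$|X(\xi)|^2=c^2|\eta_1|^2+2cu\operatorname{Re}(\bar w\eta_1)+u^2+c^2(1-|w|^2)|\eta'|^2=p_\zeta(\xi).$$
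Set $\ell(\xi)=\gamma(X(\xi))$, so that $\ell^*\ell=p_\zeta I$. The entries of $\ell$ are affine in $\xi$, and we extend them to $\mathbb C^d$ as polynomials.

If $d$ is even, then $\zeta$ is real and $\ell(\zeta)=0$. We take $\zeta_\alpha=\zeta$ for every row.

If $d$ is odd, the off-diagonal blocks of $\ell$ are linear in $\eta'=\xi'-a$, so they vanish at both $\zeta$ and $\bar\zeta$. The upper diagonal block is $X_1I$, which vanishes at $\zeta$. The lower diagonal block has the conjugate coefficients, so it vanishes at $\bar\zeta$. We take $\zeta_\alpha=\zeta$ for the upper rows and $\zeta_\alpha=\bar\zeta$ for the lower rows.

In either case Lemma 2 gives a continuous map $T:Z\to GL(E^n)$.

**The boundary values.** For $(w,a)\in\partial Z$, put
$$y=\big(w,\sqrt{1-|w|^2}\,a\big)\in S^{2r-1}.$$
On $\partial Z$ we have $t_\zeta(\xi)=c\bar w\eta_1+u$. If $|w|=1$, then $X=(wt_\zeta,0)$ and $y=(w,0)$. If $|a|=1$, then $\zeta$ is real, $t_\zeta=u$ and $X=t_\zeta y$. In both cases
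$$\ell(\xi)=\operatorname{diag}\big(t_{\zeta_\alpha}(\xi)\big)\,\gamma(y).$$
Consequently
$$T=\operatorname{diag}\big(S(\zeta_\alpha)\big)\,\big(\gamma(y)\otimes I_E\big)\qquad\text{on }\partial Z.\tag{5}$$

The map $T|_{\partial Z}$ is null-homotopic because it extends to $Z$. Since $d\ge2$, each map $\zeta_\alpha:\partial Z\to S^{2d-1}$ omits the point $(0,\dots,0,i)$, and so is null-homotopic. By (5), $\gamma(y)\otimes I_E$ is null-homotopic as well.

On the other hand, the real inner product of $y$ with $(w,a)$ is positive on $\partial Z$. Hence $y$ is homotopic to the radial homeomorphism $\partial Z\to S^{2r-1}$. It follows that $\gamma(y)\otimes I_E$ represents $k$ times a generator of $\pi_{2r-1}(GL(\mathbb C))$. This contradiction proves Theorem A. ∎

## 3. Tools for Theorems B and C

From now on $d\ge3$. Let $\Pi$ be the spectral projection of $A$ for $[0,1)$, let $N$ be its rank, and put
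$$m=N-k.$$
If $N=\infty$, every $\mu_j$ is less than 1 and there is nothing to prove. Otherwise $\mu_{k+m}<\lambda_k$, so our task is to bound $m$ from below.

Let $\chi$ be the indicator function of $\Omega$, let $V=|\Omega|$, and let $v_d$ be the volume of the unit ball. Put
$$W=\frac{v_dV}{(2\pi)^d}=\frac{V}{(4\pi)^{d/2}\,\Gamma(d/2+1)},\qquad d\nu=\frac{|\hat\chi(\xi)|^2}{(2\pi)^dV}\,d\xi.$$
Then $\nu$ is a probability measure. Since $|\hat\chi|\le V$,
$$\nu(|\xi|\le r)\le Wr^d.\tag{6}$$

Let $\sigma$ be surface measure on $S^{d-1}$. We use the standard formula [9, Lemma 5.2]
$$\iint F(\omega-\omega')\,d\sigma(\omega)\,d\sigma(\omega')=|S^{d-2}|\int F(\xi)\frac{h(\xi)}{|\xi|}\,d\xi,\tag{7}$$
where $h(\xi)=(1-|\xi|^2/4)^{(d-3)/2}$ for $|\xi|<2$ and $h(\xi)=0$ otherwise. Schatten norms are written $\|\cdot\|_{S_p}$.

For $g\in L^2(\sigma)$, put
$$\mathcal Hg(x)=(2\pi)^{-d/2}\int e^{i\omega\cdot x}g(\omega)\,d\sigma(\omega).$$
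Define operators on $L^2(\sigma)$ by
$$M=\mathcal H^*\chi\mathcal H,\qquad L=M-\sum_{j=1}^d\omega_jM\omega_j.$$
Their kernels are
$$M(\omega,\omega')=(2\pi)^{-d}\hat\chi(\omega-\omega'),\qquad L(\omega,\omega')=\tfrac12|\omega-\omega'|^2M(\omega,\omega').$$
The operator $M$ is nonnegative and of trace class. Moreover,
$$L\le M,\qquad\operatorname{tr}L=0,\qquad\langle Lg,g\rangle=-Q(\mathcal Hg).$$

**Lemma 3.** *The operator $L$ has at most $m$ positive eigenvalues. In particular, $m\ge1$.*

*Proof.* Let $L$ be positive definite on a finite-dimensional space $G$. For $\psi\in E$ and $g\in G$, put $v=\psi+\mathcal Hg$. Since $-\Delta\mathcal Hg=\mathcal Hg$ and $\psi\in H^1_0(\Omega)$,
$$Q(v)=Q(\psi)-\langle Lg,g\rangle.$$
Suppose $\Pi v=0$. Then $Q(v)\ge0$, so $g=0$ and $Q(\psi)=0$. Together with $\Pi\psi=0$, this gives $A\psi=\psi$. Testing against $e^{-i\xi\cdot x}$ yields $(|\xi|^2-1)\hat\psi=0$, so $\psi=0$.

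Thus $(\psi,g)\mapsto\Pi v$ is injective, and $k+\dim G\le N$. Finally, $L$ is nonzero and has trace zero, so it has a positive eigenvalue. ∎

The next lemma shows that $\nu$ has mass at low frequencies. It replaces any assumption on the boundary. For $s>0$, put
$$\beta_s=\int\Big(1-\frac{|\xi|^2}{4s}\Big)_+^{d/2+2}d\nu,\qquad Y_s=\frac{8s^{d/2+2}\,W}{(d+2)(d+4)}.$$

**Lemma 4.** *(a) $N\beta_s\ge Y_s$ for $0<s\le1$. (b) $k\le3.7\,W\beta_{1+4/d}$.*

*Proof.* Let $\phi(\xi)=(s-|\xi|^2)_+$, so that $Y_s=(2\pi)^{-d}V\int\phi^2$. By the arithmetic–geometric mean inequality,
$$\phi(\eta+\xi/2)\,\phi(\eta-\xi/2)\le\big(s-|\xi|^2/4-|\eta|^2\big)_+^2.$$
Integrating in $\eta$ gives $\phi*\phi(\xi)\le(1-|\xi|^2/4s)_+^{d/2+2}\int\phi^2$. Hence the operator $G=\chi\phi(D)\chi$ on $L^2(\Omega)$ satisfies
$$\|G\|_{S_2}^2=(2\pi)^{-d}V\int\phi*\phi\,d\nu\le Y_s\beta_s.$$

(a) By the spectral theorem, $-Q(u)\le\|\Pi u\|^2$ on $H^1(\Omega)$. In particular,
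$$(1-|\xi|^2)V\le\|\Pi e^{i\xi\cdot x}\|^2.$$
Multiply by $(2\pi)^{-d}\phi(\xi)$ and integrate. Since $s\le1$, we obtain
$$Y_s\le\operatorname{tr}(\Pi G)\le\sqrt N\,\|G\|_{S_2}\le\sqrt{NY_s\beta_s}.$$

(b) Take $s=1+4/d$. By (1), $\langle G\psi,\psi\rangle\ge(s-1)\|\psi\|^2$ on $E$. Hence $k(s-1)^2\le Y_s\beta_s$, that is,
$$k\le\frac12\cdot\frac{d+4}{d+2}\Big(1+\frac4d\Big)^{d/2}W\beta_s.$$
The inequality $\log(1+x)\le x-\frac{x^2}{2(1+x)}$ for $x\ge0$ gives $\frac d2\log(1+\frac4d)\le2-\frac4{d+4}$. Also $\log\frac{d+4}{d+2}\le\frac2{d+2}\le\frac4{d+4}$. So the coefficient is at most $e^2/2<3.7$. ∎

The last lemma is an explicit form of the usual $TT^*$ argument of Tomas and Strichartz.

**Lemma 5.** $\displaystyle\|M\|\le\frac{2d}{\pi(d-2)}\big(\Gamma(d/2+1)\,W\big)^{2/d}$.

*Proof.* Let $f\in L^2(\Omega)$ have norm one, and extend it by zero. The spectral measure of $f$ for the Laplacian on $\mathbb R^d$ has a continuous density, whose value at 1 is $\frac12\|\mathcal H^*f\|^2$. The kernel of the free propagator $e^{it\Delta}$ has modulus $(4\pi|t|)^{-d/2}$, and $\|f\|_{L^1}^2\le V$. Fourier inversion therefore gives
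$$\|\mathcal H^*f\|^2\le\frac1\pi\int_{\mathbb R}|\langle e^{it\Delta}f,f\rangle|\,dt\le\frac1\pi\int_{\mathbb R}\min\Big(1,\frac V{(4\pi|t|)^{d/2}}\Big)dt=\frac{2d}{\pi(d-2)}\cdot\frac{V^{2/d}}{4\pi}.$$
The supremum of the left side over $f$ is $\|M\|$. ∎

## 4. Proof of Theorem B

**Proposition 6.** *For $d\ge20$,*
$$m\ge\min\Big\{\frac{0.42\,W}{d+3},\ \frac{5.4\,W^{1-5/d}}{d^{3/2}}\Big\}.$$

*Proof.* Put $\beta=\beta_{1+4/d}\ge\beta_1$. Lemma 4 gives
$$(3.7\,W\beta+m)\,W\beta\ge NW\beta\ge\frac{8W^2}{(d+3)^2}.$$
If $m\ge0.3\,W\beta$, the left side is at most $400m^2/9$, and so $m\ge0.42\,W/(d+3)$. Otherwise the left side is at most $4(W\beta)^2$, and
$$\beta\ge\frac{\sqrt2}{d+3}.\tag{8}$$
We assume (8) from now on.

We first compare $\beta$ with $\int h\,d\nu$. Put $n=d/2$ and $x=d|\xi|^2/8$. The integrand of $\beta$ is $(1-\frac x{n+2})_+^{n+2}$, while $h\ge(1-\frac xn)_+^n$. For $t\ge4$ and $y=x/t<1$,
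$$\partial_t\Big(1-\frac xt\Big)^t=(1-y)^t\int_0^y\frac{u\,du}{(1-u)^2}\le\frac{y^2(1-y)^{t-2}}2\le\frac2{t^2}\Big(1-\frac2t\Big)^{t-2}\le\frac1{2t^2}.$$
Integrating over $n\le t\le n+2$ gives
$$\int h\,d\nu\ge\beta-\frac4{d(d+4)}.$$

Now use (8), the bound $h\le1$, and (6) with $r=0.74\,W^{-1/d}$. We obtain
$$\int|\xi|\,h\,d\nu\ge\frac rd\Big(\frac{\sqrt2\,d}{d+3}-\frac4{d+4}-d\,(0.74)^d\Big)\ge\frac rd.$$
The last step holds because the bracket increases for $d\ge20$ and exceeds $1.01$ at $d=20$.

By log-convexity of $\Gamma$,
$$\frac{|S^{d-2}|}{2v_d}=\frac{d\,\Gamma(d/2)}{2\sqrt\pi\,\Gamma((d-1)/2)}\ge d\sqrt{\frac{d-2}{8\pi}}\ge0.189\,d^{3/2}.$$
Formula (7) therefore yields
$$\operatorname{tr}(LM)=\frac{|S^{d-2}|}{2v_d}\,W\int|\xi|\,h\,d\nu\ge0.1398\,d^{1/2}\,W^{1-1/d}.$$

On the other hand, Lemma 3 and $L\le M$ give
$$\operatorname{tr}(LM)\le\|M\|\operatorname{tr}L_+\le m\|M\|^2.$$
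Lemma 5 and Stirling's bound $\Gamma(n+1)\le\sqrt{2\pi n}\,(n/e)^ne^{1/(12n)}$ give
$$\|M\|\le\frac{d\,(\pi d)^{1/d}e^{1/(3d^2)}}{\pi e\,(d-2)}\;d\,W^{2/d}\le0.1602\,d\,W^{2/d}.$$
Here the fraction decreases in $d$ and equals $0.16017\ldots$ at $d=20$. Since $0.1398/0.1602^2>5.4$, the proposition follows. ∎

It remains to bound $W$ from below. Let $j_\alpha$ be the first positive zero of the Bessel function $J_\alpha$, and keep $n=d/2$. Since $\lambda_1\le1$, the Faber–Krahn inequality [5, 14] gives $V\ge v_d\,j_{n-1}^{\,d}$. Hence
$$W\ge\frac{(j_{n-1}/2)^d}{\Gamma(n+1)^2}\ge\Big(\frac e2\Big)^d\,\frac{(j_{n-1}/n)^{2n}}{\pi d\,e^{1/(3d)}}.\tag{9}$$

The function $j_\alpha-\alpha$ is positive and concave on $[0,\infty)$ [4], and hence nondecreasing. Since $j_9=13.354\ldots$, we have $j_{n-1}\ge n+3.35$ for $n\ge10$. Thus $(j_{n-1}/n)^{2n}\ge1.335^{20}>323$, and
$$W\ge w_d:=\frac{100}d\Big(\frac e2\Big)^d\qquad(d\ge20).$$

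We have $w_{20}>2313$. Therefore, at $d=20$,
$$0.42\,w_d>d(d+3)\qquad\text{and}\qquad5.4\,w_d^{3/4}>d^{5/2}.$$
In the second inequality the left side exceeds $1800$ and the right side is less than $1789$. Both inequalities persist for all $d\ge20$, because $w_{d+1}/w_d>1.29$ and $1.29^{3/4}>(21/20)^{5/2}$. Since $1-5/d\ge3/4$, Proposition 6 gives $m>d$. This proves the first assertion.

For the second, recall that $j_\alpha=\alpha+1.855\ldots\,\alpha^{1/3}+o(1)$ as $\alpha\to\infty$ [1, §9.5]. By (9), $W\ge(e/2)^d\exp(d^{1/3})$ for large $d$. Proposition 6 then gives $m\ge(e/2)^d$ for large $d$. The finitely many remaining dimensions are covered by Theorem A if $c$ is small enough. ∎

## 5. Proof of Theorem C

Implied constants may depend on $d$ and on the parameters $q,\delta,\varepsilon$ below, but never on $\Omega$ or $k$. We use two published restriction estimates.

**Frank–Sabin** [11]. For $b\in L^{(d+1)/2}(\mathbb R^d)$,
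$$\|\mathcal H^*b\,\mathcal H\|_{S_{d+1}}\lesssim\|b\|_{L^{(d+1)/2}}.\tag{10}$$

**Tao's bilinear estimate** for elliptic surfaces [24], after parabolic rescaling as in [25]; see also [10] for the sphere. Let $d=3$ and $2<q<5/2$, so that the dual exponent satisfies $q'>5/3$. Fix $c>0$, and let $t$ be sufficiently small. Suppose the supports of $g$ and $g'$ lie in a common set of diameter at most $t$ and are at distance at least $ct$. Then
$$\|\mathcal Hg\,\mathcal Hg'\|_{L^{q'}(\mathbb R^3)}\lesssim t^{4/q-2}\|g\|\,\|g'\|.\tag{11}$$

We may assume $m\le k$. Lemma 4(b) then gives $1\le k\le N\lesssim V$. It suffices to prove $m\gtrsim V^\theta$.

For a cap $\tau=\{\omega\in S^{d-1}:|\omega-\omega_0|\le\delta\}$ of small radius $\delta$, let $L_\tau$ and $M_\tau$ be the compressions of $L$ and $M$ to $L^2(\tau)$. Then $\operatorname{tr}L_\tau=0$, and $L_\tau$ has at most $m$ positive eigenvalues. For $2\le p\le\infty$, Hölder's inequality gives
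$$\|L_\tau\|_{S_1}=2\operatorname{tr}(L_\tau)_+\le2m^{1-1/p}\|L_\tau\|_{S_p}.\tag{12}$$
Interpolating between $S_1$ and $S_p$, we also get
$$\|L_\tau\|_{S_2}\le2m^{1/2-1/p}\|L_\tau\|_{S_p}.\tag{13}$$

Two points at distance at most $\delta$ both lie in $\tau$ for a set of centres $\omega_0$ of measure $\gtrsim\delta^{d-1}$. Average over $\omega_0$ and use (7). This shows that for each continuous $F\ge0$, some cap of radius $\delta$ satisfies
$$\iint_{\tau\times\tau}F(\omega-\omega')\,d\sigma\,d\sigma\gtrsim\int_{|\xi|\le\delta}\frac{F(\xi)}{|\xi|}\,d\xi.\tag{14}$$

Put
$$I(r)=\int_{|\xi|\le r}|\xi|^3|\hat\chi(\xi)|^2\,d\xi.$$
Then $I(1)\lesssim V$. By (7), every cap of radius $\delta$ satisfies $\|L_\tau\|_{S_2}^2\lesssim I(2\delta)$. By (14), some cap satisfies $\|L_\tau\|_{S_2}^2\gtrsim I(\delta)$.

If $d\ge4$, let $p=d+1$ and $q=(d+1)/2$. If $d=3$, let $p=\infty$ and $2<q<5/2$. In both cases $q>2$.

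**Step 1.** *There is a constant $C\ge4$ such that $\|L_\tau\|_{S_p}\lesssim I(C\delta)^{1/q}$ for all small $\delta$.*

Choose a smooth radial function $\varphi$ equal to 1 on $|\xi|\le1$ and supported in $|\xi|\le2$. Define $b_t$ on $\mathbb R^d$ by
$$\hat b_t(\xi)=\tfrac12|\xi|^2\varphi(\xi/t)\,\hat\chi(\xi).$$
Since $0\le\chi\le1$, we have $\|b_t\|_{L^\infty}\lesssim t^2$. By Plancherel's theorem, $\|b_t\|_{L^2}^2\lesssim t\,I(2t)$. Hence
$$\|b_t\|_{L^q}\lesssim t^{2-3/q}I(2t)^{1/q}.\tag{15}$$
If $g$ and $g'$ are supported in a common set of diameter at most $t$, then
$$\langle Lg,g'\rangle=\int_{\mathbb R^d} b_t\,\mathcal Hg\,\overline{\mathcal Hg'}.$$
For $d\ge4$, the claim follows from (10) and (15) with $t=2\delta$.

For $d=3$, take a Whitney decomposition of $\tau\times\tau$ off the diagonal into products $U\times U'$. Each product has a dyadic scale $t\le C\delta/2$, with $\operatorname{diam}(U\cup U')\le t$ and $\operatorname{dist}(U,U')\ge ct$. At each scale the sets $U$ have bounded overlap, as do the sets $U'$. By (11), (15) and the Cauchy–Schwarz inequality,
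$$|\langle L_\tau g,g\rangle|\lesssim\sum_t t^{2-3/q}\,t^{4/q-2}\,I(C\delta)^{1/q}\|g\|^2\lesssim I(C\delta)^{1/q}\|g\|^2.$$

**Step 2: an upper bound for the trace norm.** Step 1 and (13) give, for all small $\delta$,
$$I(\delta)\lesssim m^{1-2/p}\,I(C\delta)^{2/q}.$$
Fix $\varepsilon>0$. Since $2/q<1$, $m\ge1$ and $I(1)\lesssim V$, finitely many iterations give a radius $\delta=\delta(d,q,\varepsilon)>0$ with
$$I(2\delta)\lesssim m^\kappa V^{\varepsilon},\qquad\kappa=\frac{1-2/p}{1-2/q}.$$
Fix this $\delta$. By (12) with exponent 2, every cap of radius $\delta$ satisfies
$$\|L_\tau\|_{S_1}\lesssim\sqrt{m\,I(2\delta)}\lesssim m^{(1+\kappa)/2}\,V^\varepsilon.\tag{16}$$

**Step 3: a lower bound for the trace norm.** Lemma 4(a) with $s=\delta^2/4$, together with $N\lesssim V$, gives $\nu(|\xi|\le\delta)\gtrsim1$. By (6) and the pigeonhole principle, there is $t$ such that
$$V^{-1/d}\lesssim t\le\delta,\qquad\nu\big(t/2<|\xi|\le t\big)\gtrsim V^{-\varepsilon}.$$

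Fix $\rho\in C_c^\infty(\mathbb R^d\setminus\{0\})$ equal to 1 on $1/2\le|\xi|\le1$, and put $\tilde\rho(\xi)=2\rho(\xi)/|\xi|^2$. Let $K$ be the operator on $L^2(\tau)$ with kernel
$$\rho\Big(\frac{\omega-\omega'}t\Big)M(\omega,\omega')=t^{-2}\,\tilde\rho\Big(\frac{\omega-\omega'}t\Big)L(\omega,\omega').$$

Multiplying a kernel by $\hat f(\omega-\omega')$ amounts to integrating unitary conjugates of the operator against $f$. This increases any Schatten norm by a factor of at most $\|f\|_{L^1}$. Using (10) with $b=\chi$, we conclude that
$$\|K\|_{S_1}\lesssim t^{-2}\|L_\tau\|_{S_1},\qquad\|K\|_{S_{d+1}}\lesssim\|M_\tau\|_{S_{d+1}}\lesssim V^{2/(d+1)}.$$
By (14), we can choose $\tau$ so that $\|K\|_{S_2}^2\gtrsim t^{-1}V^{1-\varepsilon}$. Hölder's inequality
$$\|K\|_{S_2}^2\le\|K\|_{S_1}^{1-1/d}\,\|K\|_{S_{d+1}}^{1+1/d}$$
now gives
$$\|L_\tau\|_{S_1}^{1-1/d}\gtrsim(tV)^{1-2/d}\,V^{-\varepsilon}.$$
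Since $tV\gtrsim V^{1-1/d}$, it follows that $\|L_\tau\|_{S_1}\gtrsim V^{1-2/d-2\varepsilon}$.

**Conclusion.** Comparing with (16), we obtain
$$m^{(1+\kappa)/2}\gtrsim V^{1-2/d-3\varepsilon}.$$
For $d\ge4$ we have $(1+\kappa)/2=(d-2)/(d-3)$, which gives every $\theta<1-3/d$. For $d=3$ we have $(1+\kappa)/2\to3$ as $q\to5/2$, which gives every $\theta<1/9$. ∎

The Corollary follows from Theorem A for $d=2$, from Theorem B for $d\ge20$, and from Theorem C for $3\le d\le19$.
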